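\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{lmodern,amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\DA}{\mathrm{DA}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eff}{\mathrm{eff}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}
\title[Integral motives and the zeroth slice]{Voevodsky's integral motives and the zeroth slice over one-dimensional bases}
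\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $S$ be a noetherian scheme of dimension at most one, or a smooth scheme over such a base. We prove that Voevodsky's motivic Eilenberg--MacLane spectrum over $S$ is the zeroth slice of the sphere, and that Voevodsky's motives are the modules over it. The coefficients are integral, and nothing is assumed about residue fields, ramification or excellence. Over a general base, the comparison requires inverting only the residue characteristics of points where the base is not of this form. This strengthens a theorem of Zhang, in which all residue characteristics are inverted. The geometric input is a specialization theorem for finite correspondences over an arbitrary discrete valuation ring of mixed characteristic. Its proof uses homotopies that are constant on the special fibre and overconvergent families of cycles on Berkovich spaces.
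\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Finite correspondences define a motivic Eilenberg--MacLane spectrum over every noetherian base, and the slice filtration defines another. Zhang \cite{Zhang} showed that the two agree once every positive residue characteristic is inverted. Over a base such as $\Spec\Z$, this leaves only rational coefficients. We remove the inversion at all points of codimension at most one, and at all points where the base is smooth over a one-dimensional scheme. The residue fields may be imperfect of any degree.

\subsection{The comparison with integral coefficients}

Let $S$ be noetherian of finite Krull dimension and let $R$ be a commutative ring. Write
\[
F_{S,R}:\DA(S,R)\rightleftarrows\DM(S,R):G_{S,R}
\]
for the adjunction between the stable Nisnevich categories without and with finite transfers. Voevodsky's spectrum is $HR_S=G_{S,R}(\mathbf 1)$. Let $A_{S,R}$ be the zeroth slice $s_0(\mathbf 1_S)$ with derived $R$-coefficients. In \cite[Section~2]{Zhang} one finds a map of commutative algebras and a symmetric monoidal functor
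\[
\mu_{S,R}:A_{S,R}\longrightarrow HR_S,\qquad
\Theta_{S,R}:\operatorname{Mod}_{A_{S,R}}(\DA(S,R))\longrightarrow\DM(S,R).
\]

Call a point $s\in S$ \emph{admissible} if there is a regular homomorphism $B\to(\cO^h_{S,s})_{\mathrm{red}}$ with $B$ noetherian of dimension at most one. Regular means flat with geometrically regular fibres.

\begin{theorem}\label{thm:main}
Suppose that every point of $S$ of positive residue characteristic is admissible or has residue characteristic invertible in $R$. Then $\mu_{S,R}$ is an equivalence of commutative algebras and $\Theta_{S,R}$ is a symmetric monoidal equivalence. If $f:T\to S$ is a morphism between two such schemes, the exchange map $\tau_{f,R}:f^*HR_S\to HR_T$ is an equivalence.
\end{theorem}

Theorem~1.1 of \cite{Zhang} is the case in which the second alternative holds at every point.

\begin{corollary}\label{cor:cases}
The conclusions of Theorem~\ref{thm:main} hold for every $R$, in particular for $R=\Z$, in the following cases.
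\begin{enumerate}[label=\textup{(\roman*)}]
\item $S$ has dimension at most one. For example, $S$ is the spectrum of any Dedekind domain.
\item $S$ has a smooth, or merely regular, morphism to a scheme as in \textup{(i)}.
\item $S$ is regular, and its local rings are equicharacteristic or unramified.
\end{enumerate}
For arbitrary $S$, the integral map $\mu_{S,\Z}$ is an equivalence at every point of codimension at most one.
\end{corollary}

\begin{proof}
In (i) and (ii) all points are admissible, since henselization is a regular morphism. In (iii) take for $B$ a prime field or $\Z_{(p)}$. The last assertion follows from (i) and Lemma~\ref{lem:regular}.
\end{proof}

\subsection{Specialization of finite correspondences}

For a smooth $S$-scheme $X$, let $L_S(X)$ be the Nisnevich sheaf of finite correspondences to $X$, with its transfers forgotten. The main step holds before Tate stabilization.

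\begin{theorem}[Specialization]\label{thm:special}
Let $V$ be a henselian discrete valuation ring of mixed characteristic, let $i:\Spec k\to\Spec V$ be its closed point, and let $X$ be a smooth affine $V$-scheme.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The restriction $L_V(X)\to i_*L_k(X_k)$ is an epimorphism of sheaves.
\item The map $i^*L_V(X)\to L_k(X_k)$ is an equivalence in $\DA^\eff(k,\Z)$.
\end{enumerate}
\end{theorem}

A typical example is the henselization of $\Z[t_1,t_2,\pi]/(p-t_1\pi^p-t_2\pi^{2p})$ at $(\pi)$. Its residue field is $\mathbb F_p(t_1,t_2)$, and its ramification varies with $t_1$ and $t_2$. Theorem~\ref{thm:special} is proved in Section~\ref{sec:base}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:modules}.

\subsection{Relation to previous work}

Base change for $H\Z$ was conjectured by Voevodsky \cite[Conjecture~17]{VOpen}; see also \cite[Conjecture~11.2.22]{CD}. Motives were identified with modules over fields of characteristic zero in \cite{RO}. With the characteristic inverted, this was extended to perfect fields in \cite{HKO} and to regular schemes over a field in \cite{CDInt}. The closest earlier result is \cite{Zhang}. Its argument inverts coordinate $p$-th powers and therefore gives no information at $p$.

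Over Dedekind domains of mixed characteristic, Spitzweck \cite{Sp} constructed a spectrum that represents Bloch--Levine motivic cohomology. Its pullbacks are the zeroth slices of the spheres, as is recalled in \cite[Section~1.3]{Zhang}. Whether it agrees with Voevodsky's spectrum over a Dedekind domain is recorded as unknown in \cite[Section~4.3]{EHKSY}, and Corollary~\ref{cor:cases} shows that it does. Hoyois \cite{Ho} proved localization for framed correspondences, which can be lifted along henselian pairs. The components of a finite cycle need not lift, and in Theorem~\ref{thm:special}(i) the lift may have negative coefficients. Bachmann--Hopkins \cite{BH} treat motivic Eilenberg--MacLane spaces at the characteristic through a model that does not use cycles.

Several of our methods are adapted from elsewhere. Strict homotopy invariance for overconvergent presheaves with transfers is due to Ayoub \cite{Ay}; compare also \cite{Sch}. We prove the form we need by imitating Voevodsky's argument on the affine line \cite{VPre}. The moving argument of Section~\ref{sec:base} is modelled on the injectivity theorem of that paper. The residue in Lemma~\ref{lem:residue} is a variant of the operator used for cancellation in \cite{VCan}. Henselization along the special fibre is used systematically in \cite{DKO}. Proposition~\ref{prop:collapse} is a Pontryagin--Thom argument.

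We do not settle the integral comparison at points that are not admissible. In particular, general ramified regular local rings of dimension at least two are not covered.

\subsection{Proof of the specialization theorem}

Let $\cO$ be a henselian local ring of a smooth $V$-scheme. We consider simplices of cycles over $\cO$ whose reduction modulo a uniformizer is constant. The goal is to show that they resolve the group of cycles on the special fibre.

Suppose first that $\cO$ is a discrete valuation ring. The complex then splits over the closed points $\zeta$ of the special fibre of $X$, and each summand consists of cycles in the tube around $\zeta$. If $\zeta$ is inseparable, the tube has no centre to contract to, and transfers only show that the unwanted homology is torsion. Section~\ref{sec:analytic} develops analytic tools that detect this homology in the motivic cohomology of the generic fibre. Section~\ref{sec:tube} uses Spitzweck's purity theorem to show that the detecting group is torsion-free.

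For general $\cO$, a null-homotopy found at the generic point of the special fibre extends to a dilatation of $\cO$. Section~\ref{sec:base} constructs a correspondence of degree one from $\cO$ to that dilatation. It is homotopic to the identity through a homotopy that is constant on the special fibre.

\subsection{Conventions}

Bases are noetherian of finite Krull dimension. Smooth schemes are separated and of finite type. Motivic categories are stable $\infty$-categories, and functors between them are derived. Coefficients omitted from the notation are integral, and $H_S=H\Z_S$. The algebraic simplex $\Delta^n$ has coordinates $\lambda_0,\dots,\lambda_n$. We freely use the localization sequence $j_\sharp j^*\to\mathrm{id}\to i_*i^*$ in $\DA^\eff$ and $\DA$; see \cite[Section~3, Theorem~2.21]{MV} and \cite[Theorem~6.2.1]{CD}.

\section{Cycle spectra and families of zero-cycles}\label{sec:cycles}

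\subsection{Exchange maps}

We take three facts from \cite[Propositions~2.3 and~2.5, Lemma~6.1]{Zhang}. First, $H_S$ is the stabilization of the sequential spectrum with levels $L_S(\Gm^{\wedge r})$. In this model $\tau_f$ is induced by pullback of cycles, and $HR_S=H_S\otimes R$. Second, $A_S$ commutes with pullback, $\mu_{S,R}=\mu_S\otimes R$, and
\begin{equation}\label{eq:natural}
\mu_{T,R}\simeq\tau_{f,R}\circ f^*\mu_{S,R}.
\end{equation}
Third, $\mu$ is an equivalence over the prime fields.

Let $\nu:S'\to S$ be an integral morphism whose reduced fibres are finite over the residue fields. The pullback along $\nu$ of a henselian local scheme is a finite sum of henselian local schemes. Hence $\nu_*$ is exact on Nisnevich sheaves and preserves colimits. It also preserves $\A^1$-homotopies and commutes with $\Gm$-loops. So the derived functor $\nu_*$ can be computed levelwise on any spectrum of complexes of sheaves.

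\begin{lemma}\label{lem:regular}
The map $\tau_f$ is an equivalence if $f$ is a regular morphism of affine schemes or the inclusion $S_{\mathrm{red}}\to S$. Consequently $\mu$ is an equivalence over every regular ring containing a field.
\end{lemma}

\begin{proof}
Let $B\to B'$ be regular. By Popescu's theorem \cite[Tag~07GC]{St}, $B'$ is a filtered colimit of smooth $B$-algebras $B_\alpha$. Exchange holds for smooth morphisms \cite[Section~5.1]{Zhang}. By \cite[Proposition~4.3.4, Example~6.1.13 and Theorem~11.1.24]{CD}, maps from a smooth Tate generator to $f^*H_B$ in $\DA$, and to the unit in $\DM$, commute with filtered unions of rings. This applies to the images of the $B_\alpha$ in $B'$. These images form an ind-object isomorphic to $(B_\alpha)$, because both systems are finitely presented over $B$ and have the same colimit. Passing to the colimit proves the first case.

For $\nu:S_{\mathrm{red}}\to S$, relative cycles do not see nilpotents. Thus $H_S=\nu_*H_{S_{\mathrm{red}}}$, and $\nu_*$ is an equivalence of categories. The final assertion follows from \eqref{eq:natural}, since prime fields are perfect.
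\end{proof}

The same remark about images, together with \cite[Proposition~9.3.9]{CD}, shows that relative cycles commute with such colimits.

We will twice use a tubular neighbourhood. Let $X\subset\A^N_S$ be closed and smooth over an affine base $S$. By \cite[Tag~07M7]{St}, there is a diagram
\begin{equation}\label{eq:retraction}
\A^N_S\longleftarrow X'\xrightarrow{\ \rho\ }X
\end{equation}
in which the left map is \'etale and an isomorphism over $X$, and $\rho$ is a retraction.

\subsection{Simplices with constant reduction}

Until the end of the proof of Theorem~\ref{thm:special}, we keep its notation. Let $\pi$ be a uniformizer of $V$ and $j:\Spec K\to\Spec V$ the generic point. A superscript $h$ on a $V$-algebra or an affine $V$-scheme means henselization along $\pi$.

The affine scheme $\Sym^dX$ commutes with base change and represents multiplicative polynomial laws of degree $d$ on $\cO(X)$. Its geometric points are the effective zero-cycles of degree $d$ \cite{Ry}. A \emph{family} over a $V$-algebra $B$ is a morphism $\Spec B\to\coprod_d\Sym^dX$. Let $Z(B)$ be the group of differences of families, where two differences are identified if they give the same zero-cycle at every geometric point. We use the following standard properties.
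\begin{enumerate}[label=\textup{(F\arabic*)}]
\item $Z$ commutes with filtered colimits. For reduced $B$, it is the group completion of the monoid of families.
\item For $B\to B'$ finite locally free, composition with the norm gives $N:Z(B')\to Z(B)$. At a geometric point it sums over the fibre with multiplicities.
\item For regular noetherian $B$, an effective finite relative cycle defines a family, and relative cycles embed in $Z(B)$. If $B$ is also flat over $V$, this embedding is bijective. It is compatible with pullback.
\end{enumerate}
For (F3) see \cite[Section~6]{SV96} and \cite[Corollary~3.4.6]{SV00}. Bijectivity uses that the generic points have characteristic zero.

Put $B\{n\}=B[\Delta^n]^h$. A family over $B\{n\}$ has \emph{constant reduction} if its value at a geometric point $(b,\lambda)$ with $\pi(b)=0$ is independent of $\lambda\in\Delta^n$. Let
\[
\cS_n(B)\subset Z(B\{n\})
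\]
be the subgroup generated by such families. We regard the simplicial group $\cS_\bullet(B)$ as a complex. Reduction gives an augmentation $\varepsilon:\cS_\bullet(B)\to Z(B/\pi)$. The augmented complex commutes with filtered colimits and has norms.

Consider a family over $B[\Delta^n\times\A^1]^h$ whose reduction is independent of both parameters. Its restrictions to the standard simplices of the prism $\Delta^n\times\A^1$ lie in $\cS_{n+1}(B)$. Therefore an $\A^1$-homotopy that is constant modulo $\pi$ gives a chain homotopy on $\cS_\bullet$.

\section{Overconvergent families on Berkovich spaces}\label{sec:analytic}

By a \emph{manifold} we mean an open subset of $Y^\an$, where $Y$ is a smooth affine $K$-scheme and $Y^\an$ is its Berkovich space over the completion of $K$. The value of a presheaf on a subset of a manifold is the colimit over open neighbourhoods. A product of subsets denotes the intersection of their preimages. Let $\BB\subset(\A^1)^\an$ and $\DD^n\subset(\Delta^n)^\an$ be the loci where all coordinates have absolute value at most one. For a smooth affine $V$-scheme $U$, let $U^\circ\subset U_K^\an$ be the compact set where $\cO(U)$ is bounded by one.

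An \'etale map is a local isomorphism at every point where it induces an isomorphism of completed residue fields \cite[Theorem~3.4.1]{Be93}. With Hensel's lemma, this shows that an \'etale neighbourhood of $U_k$ in $U$ has a canonical analytic section near $U^\circ$. So functions on $U^h$ give germs along $U^\circ$.

Let $W\subset Y^\an$ be a manifold. For another manifold $M$, let $Z_W(M)$ be the group of differences of families on $Y$ over $\cO(M)$ whose values at all points of $M$ are supported in $W$. The support condition is open, because $Y^d\to\Sym^dY$ is finite. Put
\[
\cC_W(M)=Z_W(M\times\DD^\bullet),\qquad h_q^W=H_q\cC_W .
\]
For compact $\Omega$ we have $\cC_W(\Omega)=Z_W(\Omega\times\DD^\bullet)$. The prism decomposition gives $h^W_q(\Omega)=h^W_q(\Omega\times\BB)$.

\subsection{Cohomology of the disc}

Fix $h=h_q^W$ and a point $y$ of a manifold $M$. Let $\BB_y\subset M\times(\A^1)^\an$ be the closed unit disc over $y$, with coordinate $t$.

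\begin{lemma}\label{lem:MV}
If $\BB_y=\Omega_1\cup\Omega_2$ with $\Omega_1,\Omega_2$ compact, then
\[
0\to h(y)\to h(\Omega_1)\oplus h(\Omega_2)\to h(\Omega_1\cap\Omega_2)\to0
\]
is exact.
\end{lemma}

\begin{proof}
Let $N\subset M\times(\A^1)^\an$ be open and let $\Omega$ be a compact subset of a manifold over $M$. Suppose that $\Psi\in\cO(\Omega)[t]$ is monic and that its roots over $\Omega$ lie in $N$. Summing over the roots, by (F2), gives
\[
[\Psi]:h(N)\to h(\Omega),\qquad[\Psi\Psi']=[\Psi]+[\Psi'].
\]
Write $\Psi\sim\Psi'$ on a set if $|\Psi-\Psi'|<|\Psi|$ there. If $\Psi$ and $\Psi'$ are monic of the same degree and $\Psi\sim\Psi'$ outside $N$, then $[\Psi]=[\Psi']$. Indeed, $\Psi+\lambda(\Psi'-\Psi)$ gives a homotopy over $\Omega\times\BB$.

We may assume that $\Omega_2$ contains the Gauss point of $\BB_y$. Choose open neighbourhoods $N_i$ of $\Omega_i$ so small that the classes and equalities under consideration are defined on $N_1$, $N_2$ and $N_1\cap N_2$. For some $\varrho>1$, the set $N_2$ contains the part $1<|t|<\varrho$ of the fibre. Shrink $N_1$ into $\{|t|<\varrho\}$, and define subsets of the projective line $\PP_y$ over $y$ by
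\[
\Sigma_1=\PP_y\setminus N_1,\qquad\Sigma_2=\BB_y\setminus N_2,\qquad\Sigma_\infty=\{|t|\ge\varrho\}\subset\Sigma_1 .
\]
The compact sets $\Sigma_1$ and $\Sigma_2$ are disjoint, and $\PP_y\setminus N_2\subset\Sigma_2\cup\Sigma_\infty$.

We claim that there is a rational function $\phi=P/Q$ with $|\phi|<1$ on $\Sigma_1$, $|\phi|>1$ on $\Sigma_2$ and $\phi(\infty)=0$. If $\Sigma_2$ is empty, take $P=0$ and $Q=1$. Otherwise, enclose $\Sigma_1$ in a finite union of strictly affinoid domains disjoint from $\Sigma_2$. By \cite[Th\'eor\`emes~1 and~2]{FM}, this union is affinoid and has the form $\{|\phi_0|\le1\}$ with $\phi_0$ rational. Take $\pi\phi_0^n$ for large $n$ and subtract its value at infinity. We take $Q$ monic. By approximation, we may take the coefficients of $P$ and $Q$ in the local ring of $M$ at $y$.

Write $s$ for the coordinate on $\Omega_1$ or $\Omega_2$, and put $\ell=t-s$. The function $|\ell|$ is bounded away from zero on $\Omega_i\times\Sigma_i$. Set
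\[
\Phi=Q+P,\qquad\Phi_0=tQ+P,\qquad\Phi_1=\ell Q+P,\qquad\Phi_2=Q+\ell P,
\]
where $\Phi_i$ is considered over $\Omega_i$ for $i=1,2$. After replacing $P$ and $Q$ by a large common power, all four polynomials are monic and
\[
\begin{array}{ll}
\Phi\sim\Phi_2\sim Q,\quad\Phi_1\sim\ell Q&\text{on }\Sigma_1,\\
\Phi\sim\Phi_0\sim\Phi_1\sim P,\quad\Phi_2\sim\ell P&\text{on }\Sigma_2,\\
\Phi_0\sim\ell Q&\text{on }\Sigma_\infty.
\end{array}
\]
We therefore have maps
\[
a_i=[\Phi_i]-[\Phi]:h(N_1\cap N_2)\to h(\Omega_i),\qquad\sigma=[\Phi_0]-[\Phi]:h(N_2)\to h(y).
\]
The map $[\ell]$ is restriction. Omitting restrictions from the notation, we obtain:
\begin{enumerate}
\item $a_1m=m$ and $a_2m=0$ for $m\in h(N_1)$, since $\Phi_1\sim\ell\Phi$ and $\Phi_2\sim\Phi$ on $\Sigma_1$;
\item $a_1m=\sigma m$ and $a_2m+\sigma m=m$ for $m\in h(N_2)$, since $\Phi_1\sim\Phi_0$ and $\Phi_2\Phi_0\sim\ell\Phi^2$ on $\Sigma_2\cup\Sigma_\infty$;
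\item $a_1m+a_2m=m$ on $\Omega_1\cap\Omega_2$ for $m\in h(N_1\cap N_2)$, since $\Phi_1\Phi_2\sim\ell\Phi^2$ on $\Sigma_1\cup\Sigma_2$.
\end{enumerate}
Surjectivity follows from (3). Suppose that $m_1\in h(N_1)$ and $m_2\in h(N_2)$ agree on the intersection. By (1) and (2), $m_i=\sigma m_2$ on $\Omega_i$ for both $i$. Finally, $\sigma$ is the identity on classes from $h(y)$, because $\deg\Phi_0-\deg\Phi=1$.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $\widetilde h$ be the sheaf associated with $h$ for open covers. Then $R\Gamma(\BB_y,\widetilde h)=h(y)$.
\end{lemma}

\begin{proof}
The space $\BB_y$ is compact Hausdorff, so the left side is the \v Cech cohomology of $h$. It can be computed with finite covers by compact sets whose interiors cover. The disc has covering dimension one \cite[Theorem~3.2.6]{Be90}. Hence a cofinal system of such covers consists of unions of two families, each with pairwise disjoint members. Since $h$ is additive on finite disjoint unions of compact sets, the alternating \v Cech complex of such a cover is the one in Lemma~\ref{lem:MV}.
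\end{proof}

\subsection{Detection on the special fibre}

Let $E_m\in\DA^\eff(K)$ be the motivic localization of $L_K(\Gm^{\wedge m})$. We view $L_K(\Gm^{\wedge m})$ as a summand of $L_K(\Gm^m)$. Let $U$ be a smooth affine $V$-scheme. Taking the colimit over \'etale neighbourhoods of the special fibre, and using homotopy invariance, gives a map
\begin{equation}\label{eq:nearby}
L_K(\Gm^{\wedge m})\bigl((U\times\Delta^\bullet)^h_K\bigr)\longrightarrow(i^*j_*E_m)(U_k).
\end{equation}
Analytification maps the same source to $\cC_W(U^\circ)$, where $W=(\Gm^m)^\an$.

\begin{proposition}\label{prop:detect}
If a homology class of degree $q$ is killed by \eqref{eq:nearby}, then its image in $h^W_q(y)$ is zero for every $y\in U^\circ$.
\end{proposition}

\begin{proof}
Let $\cF$ be the derived sheafification, for open covers of manifolds, of the homological truncation $\tau_{\le q}\cC_W$. It has finitely many homology sheaves, and $H_q\cF(y)=h^W_q(y)$. By Lemma~\ref{lem:disc} and topological proper base change,
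\begin{equation}\label{eq:ball}
\cF(\Omega)\simeq\cF(\Omega\times\BB)\qquad\text{for compact }\Omega.
\end{equation}
Put $\cF_K(Y)=\cF(Y^\an)$ and $\cF_V(U)=\cF(U^\circ)$ on smooth affine schemes over $K$ and $V$ respectively. Both are $\A^1$-invariant by \eqref{eq:ball}. For $\cF_K$, exhaust $Y^\an$ by compact sets and the line by discs. A Nisnevich cover has local sections after analytification, so $\cF_K$ is a Nisnevich sheaf.

To see that $\cF_V$ is a Nisnevich sheaf, it suffices to check excision for an affine \'etale map $U'\to U$ that is an isomorphism over $\{g=0\}$ \cite[Proposition~2.3.2 and Theorem~3.2.5]{AHW}. The fibre of $\cF_V(U)\to\cF_V(U[1/g])$ is the compactly supported cohomology of $U^\circ\cap\{|g|<1\}$. By Hensel's lemma, $U'^\circ\to U^\circ$ is bijective over this set and preserves completed residue fields there. It is proper and a local analytic isomorphism there. So it is a homeomorphism over this set that identifies the two sheaves, which proves excision.

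Analytification thus extends to a map $E_m\to\cF_K$, and restriction gives $j_*\cF_K\to\cF_V$. Since $j^*\cF_V=0$, the composite factors as
\[
j_*E_m\longrightarrow i_*i^*j_*E_m\longrightarrow\cF_V.
\]
Our class therefore vanishes in the homology of $\cF(U^\circ\times\DD^\bullet)\simeq\cF(U^\circ)$.

It remains to compare the two maps from $\cC_W(U^\circ)$ to the total complex of $Z_W(U^\circ\times\DD^\bullet\times\DD^\bullet)$. Both are quasi-isomorphisms, and restriction to the diagonal is a common left inverse. So they agree on homology. Hence the class is killed by the sheafification map $\cC_W(U^\circ)\to\cF(U^\circ)$, and we take the stalk at $y$.
\end{proof}

\subsection{Residues along a tube}

Let $f\in V[x]$ be monic and nonconstant, and let $a\in V$ be such that $f(a)$ is a unit. Put $D=\{|f|<1\}\subset(\A^1)^\an$. Let $y$ be a point of a manifold and $\xi$ the Gauss point of the $x$-line over $y$. If $z\in D$, then $x-z$ and $a-z$ have absolute value one at $\xi$. For any manifold $W$, pushforward of cycles therefore defines
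\begin{equation}\label{eq:chi}
\chi:h_q^{W\times D}(y)\longrightarrow h_q^{W\times\Gm}(\xi),\qquad
[w,z]\longmapsto\Bigl[w,\frac{x-z}{a-z}\Bigr]-[w,1].
\end{equation}

\begin{lemma}\label{lem:residue}
The map $\chi$ is injective.
\end{lemma}

\begin{proof}
Let $\gamma$ be a cycle of the complex with $\chi\gamma=\partial\beta$ near $\xi$. In the fibre over $y$, the compact sets $\{\xi\}\cup\{r\le|f|<1\}$ have intersection $\{\xi\}$. So we can choose rational powers $r_0<r_1<1$ of $|\pi|$ with two properties. First, $|f(z)|<r_0$ on the families occurring in $\gamma$. Second, $\beta$ and the equation $\chi\gamma=\partial\beta$ are defined along $\mathfrak A=\{r_0\le|f(x)|\le r_1\}$.

The $\Gm$-coordinate $u$ is bounded above and below on the finitely many families involved. Hence we can choose $\phi=f^e/\pi^{e'}$ such that, on these families,
\[
\max(1,|u|)\,|\phi|<1\ \text{ where }|f|=r_0,\qquad
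\min(r_1,|u|)\,|\phi|>1\ \text{ where }|f|=r_1 .
\]
All these conditions persist over small connected strictly affinoid neighbourhoods $M_n$ of $\{y\}\times\DD^n$, for $n=q,q+1$, chosen compatibly with the faces.

By (F3), each family is an effective cycle finite over the regular affinoid $M_n\times\mathfrak A$. Intersect it with the divisor $u\phi(x)+1=0$. The image of the intersection in $M_n\times\mathfrak A$ is Zariski closed and lies in $\{r_0<|f|<r_1\}$. It is therefore affinoid and without boundary over $M_n$, hence finite over $M_n$ \cite[Corollary~2.5.13]{Be90}. Pushing forward by $(w,x)$ gives a family in $W\times D$ over $M_n$. Call this additive operation $\operatorname{res}$.

The finiteness just proved shows that the divisor and each face of $M_n$ meet the cycle properly, also together. Proper intersections with Cartier divisors commute, so $\operatorname{res}$ commutes with the face maps. Thus $\operatorname{res}\chi\gamma=\partial\operatorname{res}\beta$.

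Consider the polynomials in $x$
\[
(x-z)\phi(x)+\lambda(a-z)\qquad\text{and}\qquad\phi(x)+\lambda,\qquad|\lambda|\le1.
\]
If $|f(x)|\ge r_1$, then $|x-z|\ge r_1$, and neither polynomial vanishes. So all their roots lie in $D$. Send $[w,z]$ to the sum of the $[w,x]$ over the roots of the first polynomial, minus the corresponding sum for the second. This is a homotopy parametrized by $\BB$. At $\lambda=0$ it is the identity. At $\lambda=1$ there are no roots with $|f|\le r_0$, so it equals $\operatorname{res}\circ\chi$. Hence $\gamma$ is a boundary.
\end{proof}

\section{Cycles in the tube of a closed point}\label{sec:tube}

The support of a family with constant reduction over $V\{n\}$ is finite over $V\{n\}$. Its special fibre is a disjoint union of sets $\{\zeta\}\times\Delta^n$, with $\zeta$ a closed point of $X_k$. Lifting idempotents gives a decomposition
\[
\cS_\bullet(V)=\bigoplus_\zeta\cS^\zeta_\bullet(V).
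\]
By (F3), the augmentation takes $\cS^\zeta_\bullet(V)$ to the integer multiples of the cycle $[\zeta]$.

\begin{proposition}\label{prop:tube}
For every closed point $\zeta$ of $X_k$, the map $\varepsilon:\cS^\zeta_\bullet(V)\to\Z[\zeta]$ is a quasi-isomorphism.
\end{proposition}

Embed $X$ in $\A^r_V$. The support of a cycle on $\A^r$ in the tube of $\zeta$ lifts uniquely to the scheme $X'$ of \eqref{eq:retraction}. Pushforward along $\rho$ makes the augmented complex for $X$ a retract of the one for $\A^r$. So for the rest of this section we take $X=\A^r_V$.

Let $f_i\in V[x]$ be a monic lift of the minimal polynomial of the $i$th coordinate of $\zeta$. Let $\mathfrak z\subset\A^r_k$ be the finite reduced scheme cut out by the $f_i(x_i)$. Put
\[
\cS^{\mathfrak z}_\bullet=\bigoplus_{\zeta'\in\mathfrak z}\cS^{\zeta'}_\bullet(V),\qquad D=\prod_{i=1}^r\{|f_i|<1\}.
\]

\subsection{Transfers and approximation}

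\begin{lemma}\label{lem:torsion}
The map $H_*\cS^\zeta_\bullet(V)\to\Z[\zeta]$ is surjective, and its kernel is torsion.
\end{lemma}

\begin{proof}
The point $\zeta$ is defined by polynomials $g_1(x_1),\dots,g_r(x_1,\dots,x_r)$, each monic in its last variable. Monic lifts define a finite flat $V$-scheme with special fibre $\zeta$. This proves surjectivity.

Choose a finite extension of discrete valuation rings $V\subset V_1$ such that all points above $\zeta$ are rational. Each of them lifts to a section $x_0$. The homotopy $x_0+\lambda(x-x_0)$ contracts the corresponding tube and is constant modulo $\pi$. So the kernel vanishes over $V_1$. By (F2), it is killed by the degree of $V_1$ over $V$.
\end{proof}

\begin{lemma}\label{lem:artin}
Analytification $H_q\cS^{\mathfrak z}_\bullet\to h^D_q(\mathrm{pt})$ is injective.
\end{lemma}

\begin{proof}
Work with normalized complexes. Suppose that $\gamma=\gamma_+-\gamma_-$ satisfies $d_0\Gamma=\gamma$ and $d_l\Gamma=0$ for $l>0$, with $\Gamma=\Gamma_+-\Gamma_-$ analytic. The families $\Gamma_\pm$ lie in $D$, so their symmetric functions are bounded by one. They are therefore families over the $\pi$-adic completion of $V\{q+1\}$. Their reductions are supported on $\mathfrak z$, hence constant.

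Extend $\gamma_\pm$ to the $(q+1)$-simplex by the degeneracy $s_0$. The boundary conditions become
\[
\Gamma_++s_0\gamma_-\equiv\Gamma_-+s_0\gamma_+\pmod{\lambda_0},\qquad\Gamma_+\equiv\Gamma_-\pmod{\lambda_l}\quad(l>0).
\]
In coordinates on the symmetric powers, with extra unknowns for the congruences, this is a finite system of polynomial equations over $V\{q+1\}$. The ring $V$ is excellent, being a discrete valuation ring of characteristic zero. By approximation for henselian pairs \cite[Tag~0AH5]{St}, the system has a solution in $V\{q+1\}$ with the same reduction. So $\gamma$ is a boundary in $\cS^{\mathfrak z}_\bullet$.
\end{proof}

\subsection{Vanishing of torsion}

We use the following theorem of Spitzweck \cite{Sp}; see also \cite[Section~4]{FS}. There is a motivic spectrum $M\Z$ over $V$ with
\[
j^*M\Z\simeq H_K,\qquad i^*M\Z\simeq H_k,\qquad i^!M\Z\simeq H_k(-1)[-2].
\]
Localization then gives a cofibre sequence of underlying motivic spectra
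\begin{equation}\label{eq:purity}
H_k\longrightarrow i^*j_*H_K\longrightarrow H_k(-1)[-1].
\end{equation}

Choose $a_i\in\{0,1\}$ such that $f_i(a_i)$ is a unit, and put
\[
C=\Spec V[x_1,\dots,x_r][f_1(x_1)^{-1},\dots,f_r(x_r)^{-1}].
\]
The substitutions $x_i\mapsto a_i$ are commuting idempotent endomorphisms of $C$. In any cohomology of $C_k$, call their joint kernel the \emph{reduced part}. It is a natural direct summand.

\begin{lemma}\label{lem:free}
For every $q$, the reduced part of the $i^*j_*H_K$-cohomology of $C_k$ in bidegree $(r-q,r)$ is torsion-free.
\end{lemma}

\begin{proof}
Let $Y$ be smooth over a field, and let $\Sigma$ be a finite reduced subscheme of the affine line whose complement has a rational point. The localization sequence of higher Chow groups gives a split exact sequence
\[
0\to H^n(Y,\Z(w))\to H^n(Y\times(\A^1\setminus\Sigma),\Z(w))\to H^{n-1}(Y\times\Sigma,\Z(w-1))\to0 .
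\]
This does not require $\Sigma$ to be separable. Applying it in each coordinate, we find that the reduced part of $H^n(C_k,\Z(w))$ is $H^{n-r}(\mathfrak z,\Z(w-r))$. This group is zero for $w=r-1$ and free for $w=r$. Now use \eqref{eq:purity}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tube}]
By Lemma~\ref{lem:torsion}, it suffices to show that a torsion class $\gamma\in H_q\cS^{\mathfrak z}_\bullet$ is zero. Let $z_1,\dots,z_r$ be the coordinates on the support of a family. Over $(C\times\Delta^n)^h$, the functions $x_i-z_i$ and $a_i-z_i$ are units. So we have a chain map
\[
\chi:\cS^{\mathfrak z}_\bullet\to L_K(\Gm^{\wedge r})\bigl((C\times\Delta^\bullet)^h_K\bigr),\qquad
[z]\mapsto\bigotimes_{i=1}^r\Bigl(\Bigl[\frac{x_i-z_i}{a_i-z_i}\Bigr]-[1]\Bigr).
\]
Its values restrict to zero on each hyperplane $x_i=a_i$.

By the cancellation theorem over $K$ \cite{VCan}, the $E_m$ form an $\Omega$-spectrum representing $H_K$. Hence $i^*j_*H_K$ is the stabilization of the sequential spectrum $(i^*j_*E_m)_m$. Its cohomology on $C_k$ in bidegree $(r-q,r)$ is
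\[
\colim_nH_q\bigl((i^*j_*E_{r+n})(C_k\times\Gm^{\wedge n})\bigr).
\]
The image of $\chi(\gamma)$ in this group is torsion and lies in the reduced part. It is zero by Lemma~\ref{lem:free}, so it vanishes at some finite stage $n$.

For $r<i\le r+n$, put $f_i=x$ and $a_i=1$. The image at stage $n$ is then the image under \eqref{eq:nearby} of $\chi(\gamma\times0)$, formed in $r+n$ variables. By Proposition~\ref{prop:detect}, the germ of $\chi(\gamma\times0)$ at the Gauss point of $(C\times\Gm^n)^\circ$ is zero.

This germ is obtained from the analytification of $\gamma\times0$ by applying \eqref{eq:chi} once in each variable. By Lemma~\ref{lem:residue}, the analytification of $\gamma\times0$ is zero. Projecting to the first $r$ coordinates shows that $\gamma$ vanishes in $h^D_q(\mathrm{pt})$. Lemma~\ref{lem:artin} gives $\gamma=0$.
\end{proof}

\section{Base change stability of \texorpdfstring{$H\Z$}{HZ} on one-dimensional bases}\label{sec:base}

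\subsection{Moving towards the generic point}

Let $\cO$ be the henselian local ring of a smooth $V$-scheme at a point of the special fibre. Choose \'etale coordinates $t_1,\dots,t_m$ at that point, and assume $m\ge1$. Put $\bar\cO=\cO/\pi$.

\begin{lemma}\label{lem:move}
Let $g\in V[t_1,\dots,t_m]$ be nonzero modulo $\pi$. There is a map of augmented complexes $\theta:\cS_\bullet(\cO[\pi/g])\to\cS_\bullet(\cO)$ whose composite with pullback from $\cO$ is chain homotopic to the identity of $\cS_\bullet(\cO)$ and equal to the identity of $Z(\bar\cO)$.
\end{lemma}

\begin{proof}
After a substitution $t_l\mapsto t_l+t_m^{e_l}$ for $l<m$ and multiplication by a unit, we have $g=g'+\pi b$ with $g'$ monic in $t_m$. In $\cO[\pi/g'^2]$, the square of $\pi/g'$ is divisible by $\pi$. So $g=g'(1+b\pi/g')$ is a unit multiple of $g'$ in the henselization. This gives an $\cO$-algebra map $\cO[\pi/g]\to\cO[\pi/g'^2]^h$. We may therefore assume that $g$ is monic in $t_m$. If $g$ is a unit of $\cO$ there is nothing to prove. Otherwise $\pi,g$ is a regular sequence, and $\cO[\pi/g]=\cO[v]/(gv-\pi)$.

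Write $g(t)=g(t_1,\dots,t_{m-1},t)$. Over $\cO[\lambda]^h$, consider the monic polynomials
\[
\Psi_1=(t-t_m)g(t)-\lambda\pi,\qquad\Psi_0=g(t)-\lambda\pi .
\]
Their reductions do not involve $\lambda$. For $e=0,1$, let $\bar B_e$ be the local factor of $\bar\cO[t]/(\Psi_e)$ at the closed point $t=t_m$. Let $B_e$ be the direct factor of $\cO[\lambda]^h[t]/(\Psi_e)$ that lifts $\bar B_e[\lambda]$. It is finite locally free over $\cO[\lambda]^h$.

Define $V[t_1,\dots,t_m]\to B_e$ by sending $t_m$ to $t$ and fixing the other coordinates. The ring $\bar B_e$ is henselian local with the same residue field as $\cO$. So modulo $\pi$ this map extends uniquely to a local homomorphism $\cO\to\bar B_e$ inducing the identity on residue fields. Since $\cO$ is ind-\'etale over the polynomial ring and $B_e$ is henselian along $\pi$, the extension lifts uniquely to $\theta_e:\cO\to B_e$. Consider
\[
\theta(\lambda)=N\circ\theta_1-N\circ\theta_0:\cS_n(\cO)\longrightarrow Z(\cO[\Delta^n\times\A^1]^h).
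\]

At $\lambda=0$, the geometric fibres of $B_1$ and $B_0$ differ, with multiplicities, by the single point $t=t_m$. By uniqueness, $\theta_1$ restricts to the identity on this section and to $\theta_0$ on the closed subscheme $\Spec(B_0/\lambda)$. Hence $\theta(0)$ is the identity. Modulo $\pi$, both terms of $\theta(\lambda)$ are independent of $\lambda$. So $\theta(1)$ is chain homotopic to the identity on $\cS_\bullet(\cO)$ and is the identity on $Z(\bar\cO)$.

At $\lambda=1$, the maps $\theta_1$ and $\theta_0$ extend to $\cO[\pi/g]$ by $v\mapsto t-t_m$ and $v\mapsto1$ respectively. The same difference of norms defines $\theta$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $\cO$ be the henselian local ring of a smooth $V$-scheme at a point of the special fibre. Then $\varepsilon:\cS_\bullet(\cO)\to L_k(X_k)(\bar\cO)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
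In relative dimension zero, this is Proposition~\ref{prop:tube} over $\cO$. Assume that $m\ge1$. Let $V'$ be the henselization of $\cO_{(\pi)}$. It is a henselian discrete valuation ring of mixed characteristic, with residue field $\kappa=\operatorname{Frac}\bar\cO$.

Let $g$ range over the polynomials in $V[t_1,\dots,t_m]$ that are nonzero modulo $\pi$, and let $\cO_1$ be obtained from $\cO$ by inverting them. Then $\cO_1/\pi=\kappa$ and $\cO_1^h=V'$. Put
\[
\cO^\flat=\colim_g\cO[\pi/g]=\cO+\pi\cO_1=\cO_1\times_\kappa\bar\cO .
\]
The common ideal $\pi\cO_1$ has the same radical in $\cO^\flat$ as $\pi$. Henselization of an ideal depends only on the ideal as a non-unital ring \cite[Section~3]{CMM}. Therefore
\begin{equation}\label{eq:milnor}
\cO^\flat\{n\}=V'\{n\}\times_{\kappa[\Delta^n]}\bar\cO[\Delta^n].
\end{equation}

Let $\gamma$ be a cycle of degree $q\ge-1$ in the augmented complex of the statement. Its image over $V'$ involves finitely many closed points $\zeta$ of $X_\kappa$, and their closures are finite over $\bar\cO$. Proposition~\ref{prop:tube} over $V'$ gives
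\[
\gamma=\partial\Gamma,\qquad\Gamma\in\bigoplus_\zeta\cS^\zeta_{q+1}(V'),
\]
where the sum is over these points.

Each family occurring in $\Gamma$ reduces to an effective integral combination of the $[\zeta]$. By (F3), its closure is a family over $\bar\cO$. Since the symmetric powers are affine, \eqref{eq:milnor} shows that $\Gamma$ comes from $\cS_{q+1}(\cO^\flat)$. The equation $\partial\Gamma=\gamma$ holds over $\cO^\flat$, because $\cO^\flat\{n\}\subset V'\{n\}$ and $\bar\cO\subset\kappa$.

By (F1), both $\Gamma$ and this equation descend to some $\cO[\pi/g]$. By Lemma~\ref{lem:move}, $\gamma$ is homologous to $\theta\gamma=\partial\theta\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
Part (i) is the surjectivity in Proposition~\ref{prop:local}.

For (ii), regard $\cS_n$ as a presheaf on smooth affine $V$-schemes. Its stalks are zero at points of the generic fibre, and equal to $\cS_n(\cO)$ at points of the special fibre. So the sheaf associated with $\cS_0$ is $L_V(X)/j_\sharp j^*L_V(X)$. By localization, it represents $i_*i^*L_V(X)$ in $\DA^\eff(V)$.

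Contracting $\Delta^n$ linearly to a vertex shows that the degeneracy $\cS_0\to\cS_n$ is an $\A^1$-homotopy equivalence of presheaves. Hence $\cS_0\to\cS_\bullet$ is a motivic equivalence. By Proposition~\ref{prop:local}, the map $\cS_\bullet\to i_*L_k(X_k)$ is a quasi-isomorphism on stalks. Thus $i_*i^*L_V(X)\to i_*L_k(X_k)$ is an equivalence, and $i_*$ is fully faithful.
\end{proof}

\subsection{Passage to singular bases}

\begin{proposition}\label{prop:curves}
If $B$ is a noetherian ring of dimension at most one, then $\mu_B$ is an equivalence.
\end{proposition}

\begin{proof}
Pullbacks to residue fields are jointly conservative in $\DA$ \cite[Proposition~4.3.17 and Example~6.1.13]{CD}. By Lemma~\ref{lem:regular} and \eqref{eq:natural}, we may assume that $B$ is reduced, henselian local and one-dimensional. Since $\mu$ is an equivalence over fields, it remains to show that $\tau_i$ is an equivalence for the closed point $i:\Spec k\to\Spec B$.

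Suppose that $B$ is a discrete valuation ring. In mixed characteristic, apply Theorem~\ref{thm:special}(ii) to each level of $H_B$. In equal characteristic, use Lemma~\ref{lem:regular} and \eqref{eq:natural}.

In general, let $\nu:\Spec B'\to\Spec B$ be the normalization. By the Krull--Akizuki theorem, $B'$ is a finite product of henselian discrete valuation rings whose residue fields are finite over $k$. Let $i':\Spec k'\to\Spec B'$ be the union of the closed points. For $X=\Gm^r$, we claim that the sequence of sheaves
\begin{equation}\label{eq:glue}
0\to L_B(X)\to\nu_*L_{B'}(X)\oplus i_*L_k(X)\to\nu_*i'_*L_{k'}(X)\to0
\end{equation}
is exact.

Relative cycles with proper support form a cdh sheaf \cite[Theorem~4.2.9]{SV00}, and proper supports in the affine scheme $X$ are finite. This gives left exactness when $\nu$ is finite. Otherwise, apply it to the finite subalgebras of $B'$ and pass to the union \cite[Proposition~9.3.9]{CD}.

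For surjectivity, it suffices that $L_{B'}(X)\to i'_*L_{k'}(X)$ is an epimorphism. On factors of mixed characteristic this is Theorem~\ref{thm:special}(i). On the other factors, let $\cO$ be a henselian local ring at a point of the special fibre. By Popescu's theorem, a cycle over its reduction $\bar\cO$ comes from a smooth algebra over the prime field. The map from that algebra to $\bar\cO$ lifts to $\cO$, and this lifts the cycle.

By \eqref{eq:glue}, the fibre of $H_B\to i_*H_k$ is $\nu_*$ of the fibre of $H_{B'}\to i'_*H_{k'}$. Let $j$ and $j'$ be the inclusions of the common set of generic points. By the case of discrete valuation rings, the latter fibre is $j'_\sharp j'^*H_{B'}$. A comparison of stalks shows that $\nu_*j'_\sharp=j_\sharp$. So $i^*$ kills the fibre of $H_B\to i_*H_k$, and $\tau_i$ is an equivalence.
\end{proof}

\section{Proof of the module comparison theorem}\label{sec:modules}

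The reconstruction theorem used in \cite{Zhang} assumes base change for all morphisms of finite type. That is not available here, so we verify the projection formula directly.

\subsection{The projection formula}

\begin{proposition}\label{prop:collapse}
For every base $S$ and every smooth $S$-scheme $X$, the canonical map $\Sigma^\infty\Z(X)\otimes H_S\to G_S(M(X))$ is an equivalence.
\end{proposition}

\begin{proof}
The assertion is local on $S$, and both sides satisfy Mayer--Vietoris in $X$. So assume that $S$ and $X$ are affine, and choose a diagram \eqref{eq:retraction}. Write $L=L_S$ and
\[
L(X\times T^r)=L(X\times\A^r)/L(X\times(\A^r\setminus0)).
\]
Forgetting transfers preserves stable equivalences; see the proof of \cite[Proposition~2.3]{Zhang}. So our map is the colimit, along the bonding maps, of the $r$-fold Tate desuspensions of
\[
a_r:\Z(X)\otimes L(T^r)\longrightarrow L(X\times T^r).
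\]
The sheaf $\mathbf P=\Z(\PP^N)/\Z(\PP^{N-1})$ maps to $\Z(T^N)$ by a motivic equivalence. It suffices to construct maps
\[
b_r:L(X\times T^r)\otimes\mathbf P\longrightarrow\Z(X)\otimes L(T^{r+N})
\]
such that $a_{r+N}b_r$ and $b_r(a_r\otimes1)$ are $\A^1$-homotopic to the $N$-fold bonding maps. The colimit is then bijective on maps from compact generators.

Let $U$ be henselian local and essentially smooth over $S$. Let $\alpha=\sum[x,y]$ be a finite cycle on $X\times\A^r$ over $U$, and let $v\in\PP^N(U)$. The support of $\alpha$ is a finite sum of local schemes. Write $\sum'$ for the part of $\alpha$ on those pieces whose closed point satisfies $x=v$.

If there is such a piece, then $v\in\A^N(U)$ and $v$ sends the closed point into $X$. For $\lambda\in\cO(U)$, the map $x+\lambda(v-x)$ on such a piece also sends the closed point into $X$. It therefore lifts uniquely to $X'$. Let $\rho_\lambda$ be the composite of this lift with $\rho$. Then $\rho_0=x$, and $\rho_1=\rho(v)$ is a section of $X$ over $U$. Define
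\[
b_r(\alpha\otimes v)=\rho(v)\otimes\sum\nolimits'[y,v-x],
\]
with value zero when there is no such piece. Consider also the two homotopies
\[
\sum\nolimits'[\rho_\lambda,y,v-x]\qquad\text{and}\qquad\sum[x,y,v-\lambda x]
\]
with values in $L(X\times T^{r+N})$. The second is taken to be zero if $v\notin\A^N(U)$.

These formulas are compatible with all morphisms of henselian local schemes. Indeed, the loci $v=x$ and $v=\lambda x$ are closed in the support. A local piece whose closed point avoids one of them is disjoint from it, and so contributes zero to the corresponding formula after any base change. The lifts to $X'$ are compatible by uniqueness. So the formulas define maps of sheaves.

The first homotopy joins $a_{r+N}b_r$ to $\sum[x,y,v-x]$. The second joins this to the bonding map $\sum[x,y,v]$. On the source of $a_r$, the coordinate $x$ is a section over $U$, and the same two homotopies take values in $\Z(X)\otimes L(T^{r+N})$. They join $b_r(a_r\otimes1)$ to the bonding map.
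\end{proof}

\subsection{Coefficient algebras and their modules}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By conservativity of points, Lemma~\ref{lem:regular} and \eqref{eq:natural}, it suffices to prove that $\mu$ with coefficients in $R$ is an equivalence over each ring $(\cO^h_{S,s})_{\mathrm{red}}$. If the residue characteristic of $s$ is zero or invertible in $R$, this is \cite[Theorem~1.1]{Zhang}. Otherwise the ring receives a regular homomorphism from a noetherian ring $B$ of dimension at most one. Proposition~\ref{prop:curves} and Lemma~\ref{lem:regular} give the integral assertion, and we tensor with $R$. So $\mu_{S,R}$ is an equivalence. The statement about $\tau_{f,R}$ follows from \eqref{eq:natural}.

The functor $\Theta_{S,R}$ is extension of scalars along $\mu_{S,R}$, followed by the symmetric monoidal functor
\[
\operatorname{Mod}_{HR_S}(\DA(S,R))\longrightarrow\DM(S,R).
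\]
This functor preserves colimits. It sends the free modules on the Tate twists of smooth schemes, which are compact generators, to the compact generators $M_R(X)(n)$. By Proposition~\ref{prop:collapse}, tensored with $R$, it is fully faithful on these generators and their shifts. Hence it is an equivalence.
\end{proof}

\end{document}
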